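\documentclass[10pt]{amsart}

\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Singular Set for Curvature Quotient Equations]
{The Dimension of the Singular Set for Curvature Quotient Equations in Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the singular set of Lipschitz hypersurfaces with prescribed curvature quotient $S_k/S_l$ in an arbitrary Riemannian manifold of dimension $n+1$. With no convexity assumption, this set is $\cH^{n-1}$-null, has locally finite $\cH^{n-2}$-measure if $l\geq1$, and is empty if $k-l\leq2$. When $k-l\geq3$ these dimensions are optimal for $l=0$ and $l=1$. For convex solutions in space forms, with $l\geq 1$ and $k-l\geq3$, we show that the dimension is at most $n-2(k-1)/(k-l)$, and we construct solutions that attain this value.
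\end{abstract}

\maketitle

\section{Introduction}
\label{section1}

This article concerns the regularity of weak solutions to the equation of prescribed curvature
\begin{equation}
\label{P}
F=f(\kappa)=\left(\frac{S_k(\kappa)}{S_l(\kappa)}\right)^{\frac1{k-l}}=\Psi,\qquad 0\leq l<k\leq n,
\end{equation}
for a hypersurface $\Sigma$ of a smooth Riemannian manifold $(\bar M^{n+1},\bar g)$. Here $\kappa$ is the vector of principal curvatures of $\Sigma$, $S_j$ is the $j$-th elementary symmetric function, $S_0=1$, and $\Psi$ is a smooth positive function on $\bar M$. We take $k\geq2$, the mean curvature case being classical. The equation is elliptic on \emph{admissible} hypersurfaces, those for which $\kappa$ lies in the cone $\Gamma=\{S_1>0,\ldots,S_k>0\}$.

The classical Dirichlet problem for Euclidean graphs was treated by Caffarelli, Nirenberg and Spruck \cite{CNSV}, by Ivochkina \cite{IVO} and, for the quotients, by Ivochkina, Lin and Trudinger \cite{ILT}. Trudinger \cite{TRU} constructed Lipschitz viscosity solutions in much greater generality, which raised the question of how regular they are. Sheng, Urbas and Wang \cite{SUW} obtained interior smoothness for special boundary values, and de Lira and Cruz \cite{LC} studied smoothness up to the boundary for graphs over Riemannian domains. Some hypothesis on the boundary data is unavoidable in such results, since there are singular solutions modelled on Pogorelov's example; see Urbas \cite{URB} and, for quotients, Liu \cite{LIU}. The general form of the question is therefore how large the singular set can be.

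For the Monge--Amp\`ere equation in $\R^n$, Mooney \cite{MOO} proved that the singular set is $\cH^{n-1}$-null and that the exponent is optimal. Hu \cite{HU} extended the codimension one bound to convex solutions of the $k$-Hessian equation. Without convexity, the singular set for that equation is known to be Lebesgue null; see \cite{SY}, \cite{YUAN} and \cite{FAN}. When $k-l\leq2$ one expects no singularities. Li and Wu \cite{LW} recently confirmed this for the quadratic Hessian equation. Interior curvature estimates for Euclidean graphs with constant $\Psi$ were then proved by Qiu and Yan \cite{QY} for $S_2$ and by Han and Ma \cite{HM} for $S_k/S_{k-2}$. For $k-l\geq3$ we know of no dimension estimate for nonconvex solutions of (\ref{P}), and of no sharp estimate for any quotient with $l\geq1$, even for convex hypersurfaces of $\R^{n+1}$.

We work with cooriented \emph{Lipschitz hypersurfaces}. These are locally graphs $t=u(x)$ of Lipschitz functions in smooth charts $(x,t)$ of $\bar M$, with the upward orientation. Such a hypersurface is a \emph{viscosity solution} of (\ref{P}) if two conditions hold. Where a $C^2$ graph touches it from above, that graph has $\kappa\in\Gamma$ and $f(\kappa)\geq\Psi$. Where an admissible $C^2$ graph touches it from below, that graph has $f(\kappa)\leq\Psi$. We denote by $\Sing\Sigma$ the closed set of points near which $\Sigma$ is not smooth.

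\begin{theorem}
\label{teorema1}
Let $\Sigma$ be a Lipschitz viscosity solution of (\ref{P}) in a Riemannian manifold $\bar M^{n+1}$.
\begin{enumerate}
\item[(i)] $\cH^{n-1}(\Sing\Sigma)=0$, and $\Sigma$ is locally a $W^{2,1}$ graph.
\item[(ii)] If $l\geq1$, then $\Sing\Sigma$ has locally finite $\cH^{n-2}$-measure, and near each point $\Sigma$ is a $W^{2,p}$ graph for some $p>1$.
\item[(iii)] If $k-l\leq2$, then $\Sigma$ is smooth.
\end{enumerate}
\end{theorem}

Nothing is assumed about convexity, the ambient curvature, the existence of a Killing field or the monotonicity of $\Psi$. In particular the theorem applies to the Lipschitz solutions of \cite{TRU} when $\Psi$ is smooth and positive. The proof of (iii) gives an interior curvature estimate in terms of the Lipschitz constant.

Part (ii) shows that the quotients are more regular than the functions $S_k$. For convex solutions we can measure the gain exactly. Set
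\begin{equation}
\label{gamma}
\gamma=\frac{2(k-1)}{k-l}.
\end{equation}

\begin{theorem}
\label{teorema2}
Let $l\geq1$ and $k-l\geq3$, and suppose that $\bar M$ has constant sectional curvature. If $\Sigma$ is a locally convex viscosity solution of (\ref{P}), then $\Sing\Sigma$ has $\sigma$-finite $\cH^{n-\gamma}$-measure. In particular
\[
\dim_{\cH}\Sing\Sigma\leq n-\frac{2(k-1)}{k-l}.
\]
When $k=n$ every Lipschitz viscosity solution is locally convex.
\end{theorem}

\begin{theorem}
\label{teorema3}
Let $k-l\geq3$. If $l\geq1$, there is a convex viscosity solution of (\ref{P}) in $\R^{n+1}$, with $\Psi$ constant, whose singular set has Hausdorff dimension exactly $n-\gamma$. If $l=0$, there are such solutions with singular sets of dimension arbitrarily close to $n-1$.
\end{theorem}

Since $\gamma=2$ when $l=1$, the dimensions in Theorem \ref{teorema1} are optimal for $l=0$ and $l=1$, and the condition $k-l\leq2$ in (iii) is necessary. For $l\geq2$ and $k-l\geq3$, outside the setting of Theorem \ref{teorema2}, our results place the optimal bound between $n-\gamma$ and $n-2$ and do not determine it.

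To prove Theorem \ref{teorema1} we compare $\Sigma$ with a hypersurface of smaller curvature lying above it. A Pogorelov type estimate confines the singularities to the set where the gap $h$ between the two vanishes. Such estimates go back to \cite{CW} and \cite{SUW}. Their two-point form, and the use of the logarithm of the distance between two graphs, are due in the Euclidean case to Qiu and Yan \cite{QY}; see also \cite{HM} and \cite{ZHOU}. Our proof of (iii) follows the scheme of \cite{LW}, \cite{QY} and \cite{HM}, in which positivity of $h$ is found at one point and then propagated.

For $k-l\geq3$ the gap does vanish, and the new step is to bound $\log (h+s)$, as $s\to0$, in $W^{1,1}$ when $l=0$ and in $W^{1,2}$ when $l\geq1$. The Newton tensors are not divergence free in a curved space, but their double divergence turns out to be integrable, and this suffices. Theorem \ref{teorema2} rests on a covering argument carried out in the space of slopes. There, and in Theorem \ref{teorema3}, we borrow from \cite{MOO} the ideas of adding a quadratic and of building examples over Cantor sets.

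Section \ref{section2} fixes the notation and collects algebraic facts. The curvature bound is proved in Section \ref{section3} and the comparison hypersurfaces are constructed in Section \ref{section4}. Section \ref{section5} contains the integral estimates. Theorems \ref{teorema1}, \ref{teorema2} and \ref{teorema3} are proved in Sections \ref{section6}, \ref{section7} and \ref{section8}.

\section{Preliminaries}
\label{section2}

Put $m=k-l$, $f_i=\partial f/\partial\kappa_i$ and
\[
\cF=\sum f_i,\qquad \cE=\sum f_i\kappa_i^2 .
\]
The following facts are standard; see \cite{CNSIII} and \cite{TRU}. The function $f$ is concave and homogeneous of degree one in $\Gamma$, it vanishes on $\partial\Gamma$, and $f_i>0$. The associated function $F$ of symmetric matrices is also concave. Hence
\begin{equation}
\label{concave}
\sum f_i\kappa_i=f,\qquad \sum f_iB_{ii}\geq F(B)
\end{equation}
for every symmetric matrix $B$ with eigenvalues in $\Gamma$. In particular $\cF\geq f(1,\ldots,1)$. For $0\leq\tau\leq1$ the same properties hold for
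\[
f_\tau(\kappa)=f\big(\kappa+\tau S_1(\kappa)(1,\ldots,1)\big)
\]
on its natural cone, which contains $\Gamma$ and lies in $\{S_1>0\}$. We have $f_\tau\geq f$ in $\Gamma$. For $\tau>0$ the ratios of the first derivatives of $f_\tau$ are at most $1+1/\tau$.

We write $S_{j;i}$, $S_{j;ip},\ldots$ for $S_j$ with the indicated variables deleted, and $S_j=0$ for $j<0$. In $\Gamma$, the function $S_j$ ($j\geq 0$) with $r$ variables deleted is positive if $j+r\leq k$. Its sum over all choices of these variables is a constant multiple of $S_j$. Also $|\kappa|\leq S_1$ in $\Gamma$, because $k\geq2$.

\begin{lemma}
\label{algebra}
Let $\kappa\in\Gamma$ and $c_0\leq f(\kappa)\leq1/c_0$. The following hold with positive constants depending only on $n$ and $c_0$.
\begin{enumerate}
\item[(a)] $S_1\geq c$, $S_k\geq c$ and $S_k\cF\leq CS_{k-1}$.
\item[(b)] If $l=0$, then $f_i\geq c/S_1$. If $l\geq1$, then $S_k\geq cS_1$.
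\item[(c)] If $m=1$, then $\cF\leq n$. If $m=2$, then $f_i(1+\kappa_i^2)\geq c\cF$ for all $i$, and $f_i\geq c\cF$ whenever $\kappa_i\leq c\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q_j=S_j/S_{j-1}$, so that $f^m=q_{l+1}\cdots q_k$. Newton's inequalities give $q_1\geq\cdots\geq q_k$ and
\begin{equation}
\label{dq}
\partial_iq_j=\frac{S_{j-1;i}^2-S_{j;i}S_{j-2;i}}{S_{j-1}^2}\geq\frac1j\,\frac{S_{j-1;i}^2}{S_{j-1}^2}.
\end{equation}
Moreover $\sum_i\partial_iq_j\leq\sum_iS_{j-1;i}/S_{j-1}\leq n$. Since $q_{l+1}\geq f$ and $S_k=f^mq_1\cdots q_l$, we get the lower bounds for $S_1$ and $S_k$ in (a) and (b). The identity
\begin{equation}
\label{fi}
\frac{mS_k}{f}f_i=S_{k-1;i}-f^mS_{l-1;i}
\end{equation}
gives the rest of (a). If $l=0$, then $kf_i/f=\sum_j\partial_iq_j/q_j\geq1/S_1$. The case $m=1$ of (c) is clear.

Let $m=2$ and $Q=q_{k-1}$. Then $q_k=f^2/Q$ and $Q\geq f$, so $\cF\leq CQ$. With $\alpha=S_{k-1;i}/S_{k-2;i}>0$ we have $S_{k-1}=(\alpha+\kappa_i)S_{k-2;i}$, and (\ref{dq}) yields
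\[
f_i=\frac f2\Big(\frac{\partial_iq_k}{q_k}+\frac{\partial_iq_{k-1}}{q_{k-1}}\Big)\geq cQ\,\frac{\alpha^2+1}{(\alpha+\kappa_i)^2}\geq\frac{cQ}{1+\kappa_i^2}.
\]
If $\kappa_i\leq0$, then $0<\alpha+\kappa_i\leq\alpha$. If $0\leq\kappa_i\leq Q/2$, then $S_{k-2}\geq S_{k-2;i}$, so $\alpha+\kappa_i\geq Q$ and $\alpha\geq\kappa_i$. In both cases $f_i\geq cQ$.
\end{proof}

Our theorems are local, and we normalize as follows. Given a point of $\Sigma$, take a chart centred there in which $\Sigma$ is the graph of $u$. After a linear change of coordinates preserving vertical lines, $\bar g(0)$ is Euclidean. Let $K\geq1$ be a Lipschitz constant of $u$. A dilation by a large factor $1/R$ keeps $K$ and replaces the data by $\bar g_{\alpha\beta}(RX)$ and $R\Psi(RX)$. We compose these functions with a fixed compactly supported smooth map of $\R^{n+1}$ which is the identity for $|X|\leq10K$. Thus we may assume that $u$ is defined on $\bar B_1\subset\R^n$, that $u(0)=0$, and that the data are defined on $\R^{n+1}$ and satisfy
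\begin{equation}
\label{small}
\|\bar g-g_{\rm eucl}\|_{C^3}+\|\Psi\|_{C^1}\leq\delta^2,\qquad 0<\sup\Psi\leq\tfrac32\inf\Psi .
\end{equation}
The small number $\delta=\delta(n,K)$ will be fixed in Section \ref{section4}.

For a smooth graph $t=v(x)$, let $\nu$ be the upward unit normal, $A_{ij}=\langle\bar\nabla_{e_i}e_j,\nu\rangle$ the second fundamental form, and $\omega=\langle\nu,\partial_t\rangle$. Note that $\omega\leq2$, and that $\omega\geq2a$ implies $|Dv|\leq1/a$. Functions on the graph are also regarded as functions of $x$. We compute in principal orthonormal frames and put $Lw=\sum f_iw_{;ii}$. For an ambient function $\chi$,
\begin{equation}
\label{Lchi}
L\chi=\sum f_i\bar\nabla^2\chi(e_i,e_i)+F\,\partial_\nu\chi .
\end{equation}
The Weingarten and Codazzi equations give
\begin{equation}
\label{Lnu}
\bar\nabla_i\nu=-\kappa_ie_i,\qquad \sum f_i\bar\nabla_i\bar\nabla_i\nu=-\cE\nu-\nabla F+O(\delta^2)\cF ,
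\end{equation}
and therefore
\begin{equation}
\label{Lomega}
\begin{split}
\omega_i&=-\kappa_i\langle e_i,\partial_t\rangle+O(\delta^2),\\
L\omega&=-\omega\cE-\langle\nabla F,\partial_t\rangle+O(\delta^2)(\cF+\cE).
\end{split}
\end{equation}
If $F=\Theta$ on the graph, for an ambient function $\Theta$, the derivative of $F-\Theta$ along a variation with normal speed $w$ is
\begin{equation}
\label{Jacobi}
\cJ w=Lw+\Big(\cE+\sum f_i\bar K(e_i,\nu)-\partial_\nu\Theta\Big)w,
\end{equation}
where $\bar K$ is the sectional curvature. All of this applies equally to $f_\tau$, with the same constants.

The next lemma pairs the tangent spaces of two hypersurfaces. The exact value of its constant will matter in Section \ref{section5}.

\begin{lemma}
\label{pairing}
Let $\nu\in T_X\bar M$ and $\nu'\in T_Y\bar M$ be unit vectors and let $\Pi:T_X\bar M\to T_Y\bar M$ be a linear isometry. There is a linear isometry $O:\nu^\perp\to\nu'^\perp$ such that
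\[
|Oe-\Pi e|^2\leq2\langle\Pi e,\nu'\rangle^2\quad\text{for all }e\in\nu^\perp .
\]
\end{lemma}

\begin{proof}
Choose the sign so that $\xi=\Pi\nu\pm\nu'$ has $|\xi|^2\geq2$. The reflection in $\xi^\perp$ sends $\Pi\nu$ to $\mp\nu'$ and moves $\Pi e$ by $2|\langle\Pi e,\nu'\rangle|/|\xi|$. Let $O$ be $\Pi$ followed by this reflection.
\end{proof}

\section{Interior Bounds for the Second Derivatives}
\label{section3}

In this section we bound the curvature of a solution wherever it lies below another admissible graph. It is essential that the bound involves no second derivatives of the upper graph.

\begin{proposition}
\label{pogorelov}
Given $a\in(0,1/4)$, there is $N=N(n,a)$ such that the following holds if $\delta\leq\delta(n,a)$. Let $B\subset B_1$ be a ball, $0\leq\tau\leq1$, and let $v\in C^\infty(\bar B)$ be admissible for $f_\tau$, with $\omega\geq2a$. Let $\Theta(x,t)$ be smooth and positive.
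\begin{enumerate}
\item[(a)] If $F_\tau[v]=\Theta$ in $B$, then $\max_{\bar B}|A|\leq C(1+\max_{\partial B}|A|)$.
\item[(b)] Let $w\in C^\infty(\bar B)$ be admissible, with $\omega\geq2a$ on its graph and $w\leq v$ on $\partial B$. If $F_\tau[v]=\Theta$ in $\{w>v\}$, then $(w-v)^{2N}|A|\leq C$ in this set.
\end{enumerate}
Here $A$ belongs to the graph of $v$. The constant $C$ depends only on $n$, $a$ and bounds for $1/\Theta$, $\Theta$, $D\Theta$, $D^2\Theta$ on that graph.
\end{proposition}

\begin{proof}
We prove (b). Part (a) is the same computation without the cutoff. Constants $C_*$ depend only on $n$ and $a$.

\emph{The cutoff.} Let $h=w-v$, so that $h\leq4/a$, and let $Q(x,t)=t^2-4a^{-2}|x|^2$. Where $h(x)>0$ define
\[
\eta(x)=\max\big\{Q\big(y-x,\,w(y)-v(x)\big):\ y\in\bar B,\ w(y)\geq v(x)\big\}.
\]
Clearly $\eta\geq h^2$. Let $y$ be a maximum point and $s=w(y)-v(x)$. Then $|y-x|<as/2$. This gives $s\leq h+s/2$, so $h\leq s\leq2h$ and $\eta\leq4h^2$. It also shows that $y\notin\partial B$, since otherwise $s\leq v(y)-v(x)\leq s/2$.

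Put $X=(x,v(x))$ and $Y=(y,w(y))$, and use primes for the graph of $w$. By maximality $dQ|_{Y-X}=\mu\langle\nu',\cdot\rangle_Y$, where $\mu=2s/\omega'$ is comparable to $h$. Let $O$ be given by Lemma \ref{pairing}, with $\Pi$ the parallel transport along the segment from $X$ to $Y$. Using the exponential maps of the two graphs, set
\[
\tilde\eta(\exp_X\xi)=Q(\exp'_YO\xi-\exp_X\xi),\qquad \varrho=\log\tilde\eta .
\]
Then $\tilde\eta\leq\eta$ near $X$, with equality at $X$. At that point $\tilde\eta_i=-\mu\langle\nu',e_i\rangle_Y$. Since $|\Pi e_i-e_i|\leq C_*\delta^2h$, it follows that
\[
|\varrho_i|\leq C_*/h,\qquad |Oe_i-e_i|\leq C_*h(\delta^2+|\varrho_i|).
\]
The coordinate accelerations of the two geodesics with velocities $e_i$ and $Oe_i$ are $\kappa_i\nu$ and $A'(Oe_i,Oe_i)\nu'$, plus Christoffel terms which differ by at most $C_*\delta^2(h+|Oe_i-e_i|)$. Hence
\[
\tilde\eta_{;ii}\geq\mu A'(Oe_i,Oe_i)-\mu\kappa_i\langle\nu',\nu\rangle_Y-C_*h^2(\delta^2+\varrho_i^2).
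\]
By (\ref{concave}), $\sum f_iA'(Oe_i,Oe_i)\geq0$ and $\sum f_i\kappa_i=\Theta$. So, with $C_1=C_1(n,a)\geq 1$,
\begin{equation}
\label{Lcutoff}
L\varrho\geq-\frac Ch-C_*\delta^2\cF-C_1\sum f_i\varrho_i^2\quad\text{at }X.
\end{equation}

\emph{The test function.} Let $N=12C_1$, $p=-\log(\omega-a)$ and $\chi=|X-X_0|^2$, for a fixed point $X_0$ of the graph. Let $\kappa_1$ be the largest principal curvature; $|A|\leq C_*\kappa_1$ because $S_1>0$. The function
\[
\log\kappa_1+N\log\eta+p+\delta\chi
\]
attains its maximum over $\{h>0\}$ at some point $X$. It suffices to prove that $h\kappa_1\leq C$ there, and we may assume $\kappa_1\geq1$. Replace $\eta$ by $\tilde\eta$ and $\kappa_1$ by $A_{11}$, with $e_1$ extended by radial parallel transport. Writing $b_i=A_{11;i}/\kappa_1$, we have at $X$
\begin{equation}
\label{critical}
|b_i+p_i+N\varrho_i|\leq C_*\delta .
\end{equation}
We differentiate the equation twice and commute derivatives by Simons' identity. Since $\Theta_{;11}\geq-C\kappa_1$, this gives
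\[
L\log A_{11}\geq\Theta\kappa_1-C-\cE-C_*\delta^2\cF-\frac1{\kappa_1}F^{ij,rs}A_{ij;1}A_{rs;1}-\sum f_ib_i^2 .
\]
Let $I=\{j: f_j>4f_1,\ \kappa_j\geq-\kappa_1/8\}$. The usual formula for $F^{ij,rs}$, concavity and the Codazzi equation imply
\[
-\frac1{\kappa_1}F^{ij,rs}A_{ij;1}A_{rs;1}\geq\frac2{\kappa_1}\sum_{j\in I}\frac{f_j-f_1}{\kappa_1-\kappa_j}A_{1j;1}^2\geq\frac54\sum_{j\in I}f_jb_j^2-C_*\delta^2\cF .
\]
For small $\delta$, (\ref{Lchi}) and (\ref{Lomega}) give $L\chi\geq\cF-C$, $p_i^2\leq C_*(\kappa_i^2+\delta^2)$ and
\[
Lp\geq\Big(1+\frac a4\Big)\cE+\sum f_ip_i^2-C-C_*\delta^2\cF .
\]
Adding these inequalities and (\ref{Lcutoff}), we obtain
\begin{equation}
\label{sum}
0\geq\Theta\kappa_1-\frac Ch+\frac a4\cE+(\delta-C_*\delta^2)\cF+\frac54\sum_{j\in I}f_jb_j^2+\sum f_i\big(p_i^2-b_i^2-C_1N\varrho_i^2\big).
\end{equation}

For $j\in I$, (\ref{critical}) gives $C_1N\varrho_j^2\leq\frac14(b_j^2+p_j^2)+C_*\delta^2$. These indices therefore contribute at least $-C_*\delta^2\cF$ to the last two sums. For $i\notin I$ we have $f_i\kappa_1^2\leq64\cE$. By (\ref{critical}), for $0<\varepsilon<1$,
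\[
b_i^2\leq(1+\varepsilon)p_i^2+C_*\varepsilon^{-1}(\varrho_i^2+\delta^2).
\]
We fix $\varepsilon=\varepsilon(n,a)$ small and use $|\varrho_i|\leq C_*/h$. Then (\ref{sum}) becomes
\[
0\geq\Theta\kappa_1-\frac Ch+\Big(\frac a8-\frac{C_*}{h^2\kappa_1^2}\Big)\cE+(\delta-C_*\delta^2)\cF .
\]
If $\delta\leq1/C_*$, this forces $h\kappa_1\leq C$.
\end{proof}

A curvature bound, together with a positive lower bound for $f$, keeps $\kappa$ in a compact subset of the cone. The Evans--Krylov and Schauder theories \cite{GT} then bound all higher derivatives in the interior. We use this without further comment.

\section{The Comparison Solutions -- The Continuity Method}
\label{section4}

We now approximate $u$ by smooth solutions and place these in a monotone family. A penalized obstacle problem keeps the gradients uniformly bounded. Vertical translations do not preserve the equation, and a parameter $\lambda$ will take their place.

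\begin{proposition}
\label{family}
There are $a$ and $\delta$, depending only on $n$ and $K$, for which Proposition \ref{pogorelov} applies and the following holds. For each $\epsilon\in(0,1/6)$ there are admissible functions $v_{\theta,\lambda}\in C^\infty(\bar B_{1/2})$, for $\theta\in[\frac12,2]$ and $\lambda\in\R$, with the properties below. We write $v_\theta=v_{\theta,0}$ and $w_\epsilon=v_{1/2,-2\epsilon}$. The constants do not depend on $\epsilon$.
\begin{enumerate}
\item[(a)] $\omega\geq2a$. Also $F[v_{\theta,\lambda}]\geq\theta\Psi$, with equality in $\bar B_{1/4}$.
\item[(b)] $v_{\theta,\lambda}$ is Lipschitz in $(\theta,\lambda)$, with $-C\leq\partial_\theta v\leq0$ and $c\leq\partial_\lambda v\leq C$.
\item[(c)] $u\leq v_1\leq u+C\epsilon$.
\item[(d)] $w_\epsilon\leq u$ on $\partial B_{1/2}$, and $F[v_\theta]=\theta\Psi$ in $\{w_\epsilon>v_\theta\}$.
\item[(e)] In $B_{1/4}$, let $\cJ$ be the operator (\ref{Jacobi}) of $v_\theta$, with $\Theta=\theta\Psi$. There is a smooth function $P$ with $a\leq P\leq2$ and $\cJ P<0$. For almost every $\theta$, the function $z_\theta=-\omega\,\partial_\theta v_\theta$ is smooth and $\cJ z_\theta=-\Psi$.
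\end{enumerate}
\end{proposition}

\begin{proof}
Let
\[
q=16K(|x|^2-\tfrac12),\qquad q_1=8K+\delta(|x|^2-1),\qquad U=\max\{u,q\}.
\]
For small $\delta$, all vertical translates of $q$ and $q_1$ have positive principal curvatures, and those of $q$ have $F\geq c(n,K)$. All translates of $-|x|^2$ have $S_1<0$. Thus $U$ is a viscosity subsolution of (\ref{P}), with $U=u$ in $\bar B_{2/3}$ and $U=8K$ on $\partial B_1$.

Fix $0\leq\zeta\in C_c^\infty(B_{1/2})$ with $\zeta=6K$ in $\bar B_{1/4}$. Choose a smooth $\phi$ with
\[
U+\zeta\leq\phi\leq U+\zeta+\epsilon,\qquad|D\phi|\leq C(n,K).
\]
Let $\beta\geq0$ be a smooth convex function vanishing on $(-\infty,0]$. We take $\beta(\epsilon)$ larger than the value of $F_\tau$ at every admissible point of every vertical translate of $\phi$, for all $\tau\leq 1$. For fixed $\tau\in(0,1]$ and for $\sigma\in[0,1]$ consider
\begin{equation}
\label{penalized}
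\begin{split}
F_\tau[v]&=\Theta:=(1-\sigma)F_\tau[q_1](x)+\sigma\big(\theta\Psi(x,v)+\beta(v-\phi-\lambda)\big)\quad\text{in }B_1,\\
v&=8K+\lambda\quad\text{on }\partial B_1 .
\end{split}
\end{equation}
The function $F_\tau[q_1]$ is positive and is $O(\delta)$ in $C^1$. For $\sigma=\lambda=0$ a solution is $q_1$.

\emph{Height and boundary gradient.} Every admissible solution satisfies
\[
q+\lambda\leq v\leq8K+\lambda+1-|x|^2 .
\]
Indeed, at a positive maximum of $q+\lambda-v$ we would have $\beta=0$ and $c(n,K)\leq F_\tau[v]=O(\delta)$. Likewise, no translate of $-|x|^2$ touches $v$ from above at an interior point. Hence $|v-\lambda|\leq9K$, and $|Dv|\leq32K$ on $\partial B_1$.

\emph{Gradient.} Let $\chi=1+|x|^2+(t-\lambda)^2$. Convexity gives $\beta\leq C\beta'$ on the graph, so $\Theta+|D\Theta|\leq C(\delta+\sigma\beta')$. From (\ref{Lchi}), (\ref{Lomega}) and (\ref{Jacobi}) we get, for small $\delta$,
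\begin{equation}
\label{Jchi}
\cJ\chi\geq\tfrac12(\cF+\cE)-C_2\sigma\beta',\qquad \cJ\omega\leq-\sigma\beta'+C_2\delta(\cF+\cE),
\end{equation}
where $C_2=C_2(n,K)$. Choose $a\leq1/(4C_2)$ so small that $\omega>2a\chi$ whenever $|Dv|\leq32K$ and $|v-\lambda|\leq9K$. Then fix $\delta$ so small that Proposition \ref{pogorelov} applies and
\begin{equation}
\label{JP}
\cJ(\omega-a'\chi)\leq-\tfrac12\sigma\beta'-\tfrac a4\cF\qquad\text{for }a'=a\text{ and }a'=2a .
\end{equation}
Call a solution \emph{good} if $\omega\geq2a\chi$. The solution $q_1$ is good. For a good solution the inequality is strict, since (\ref{JP}) excludes an interior zero minimum. Moreover $P=\omega-a\chi\geq a$ is a strict supersolution. So $\cJ$ obeys the maximum principle and its Dirichlet problem is uniquely solvable.

\emph{Second derivatives.} In this step constants may depend on $\tau$ and $\epsilon$. Let $v$ be good. Let $a^{ij}$ be the derivative of $F_\tau$ with respect to $D_{ij}v$, divided by $\cF$. This matrix is uniformly elliptic, and $|a^{ij}D_{ij}v|\leq C$ by (\ref{concave}).

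Denote by $y_\alpha$ the functions $x_iD_jv-x_jD_iv$, which vanish on $\partial B_1$. Differentiating the equation gives $|a^{ij}D_{ij}y_\alpha|\leq C(1+|D^2v|)$. In $B_1\setminus B_{1/2}$ we have $|D^2v|\leq C(1+\sum|Dy_\alpha|)$, because the equation controls the double radial derivative. Hence each function $y=\pm y_{\alpha_0}+\sum y_\alpha^2$ satisfies $a^{ij}D_{ij}y\geq-C$ there, and so $y\leq C(1-|x|^2)$. This bounds $Dy_\alpha$, and thus $D^2v$, on $\partial B_1$. Proposition \ref{pogorelov}(a) bounds $D^2v$ in $B_1$, and global higher order estimates follow from \cite[Chapter 17]{GT}.

By these estimates and the implicit function theorem, the projection from the set of good solutions to the convex set of parameters $(\sigma,\theta,\lambda)$ is a proper local homeomorphism. It is therefore a covering map and has a smooth global section. From now on $v=v_{\theta,\lambda}$ denotes this section at $\sigma=1$.

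\emph{Estimates independent of $\tau$.} Differentiation of (\ref{penalized}) gives
\[
\cJ(\omega\,\partial_\theta v)=\Psi,\qquad \cJ(\omega\,\partial_\lambda v)=-\beta',
\]
with boundary values $0$ and $\omega$. By (\ref{Jchi}), (\ref{JP}) and the maximum principle,
\[
-CP\leq\omega\,\partial_\theta v\leq0,\qquad c\chi\leq\omega\,\partial_\lambda v\leq CP,
\]
which is (b). The choice of $\beta$, applied at a maximum of $v-\phi$, shows that
\begin{equation}
\label{obstacle}
v\leq\phi+\lambda+\epsilon .
\end{equation}
Thus $v\leq\lambda+K$ on $\partial B_{2/3}$, and comparison with translates of $-|x|^2$ gives $v\leq\lambda+2K$ in $B_{2/3}$. So the penalty vanishes in $\bar B_{1/4}$, which gives (a). Also (\ref{obstacle}) gives $w_\epsilon\leq\phi-\epsilon$, which implies (d).

Let $\theta<1$. For large $\lambda$ we have $v_{\theta,\lambda}>U$. Decrease $\lambda$. A first contact with $\lambda>0$ would be interior, and at that point $F_\tau[v]=\theta\Psi<\Psi$. This is impossible because $U$ is a subsolution. Letting $\lambda\to0$ and $\theta\to1$, we get $v_1\geq U$.

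\emph{The limit $\tau\to0$.} Apply Proposition \ref{pogorelov}(b) in $B_1$ with $w=q_1+\lambda-K$. It bounds the curvature in $B_{2/3}$ independently of $\tau$. So $v$ is bounded in every $C^j(\bar B_{1/2})$, and by its linear equation so is $\partial_\theta v$. Along a sequence $\tau\to0$ we obtain a family, admissible for $f$, which satisfies (a), (b), (d), (\ref{JP}) and $v_1\geq u$. It is Lipschitz in $\theta$ with values in each Hilbert space $W^{j,2}(B_{1/2})$, hence differentiable for almost every $\theta$. This proves (e).

Finally, let $\theta>1$ and increase $\lambda$ from $-\infty$. While $\lambda<-2\epsilon$ we have $v_{\theta,\lambda}<u$ on $\partial B_{1/2}$, by (\ref{obstacle}). An interior first contact is impossible because $F[v]>\Psi$. Hence $v_{1,-2\epsilon}\leq u$, and (c) follows from (b).
\end{proof}

From now on, constants may depend on $n$, $K$, $\bar g$ and $\Psi$, but not on $\epsilon$, $\theta$ or the small parameter $s$ used below. The functions
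\[
h_\epsilon=v_{1/2}-v_1\geq0
\]
are uniformly bounded and uniformly Lipschitz. We fix a sequence $\epsilon\to0$ along which they converge uniformly to a Lipschitz function $h$. By (b), (c), (d) and Proposition \ref{pogorelov},
\begin{equation}
\label{Abound}
(w_\epsilon-v_\theta)_+^{2N}\,|A[v_\theta]|\leq C\quad\text{in }B_{1/2},\qquad\tfrac12\leq\theta\leq1 .
\end{equation}
Taking $\theta=1$ and $\epsilon\to0$, we conclude that
\begin{equation}
\label{regular}
u\text{ is smooth in }\{h>0\},\qquad|D^2u|\leq Ch^{-2N}.
\end{equation}
It remains to estimate the zero set of $h$.

\section{Integral Estimates}
\label{section5}

Let $T_j=\partial S_j/\partial A$ be the Newton tensor of $S_j$, with $T_0=0$. Its eigenvalues are $S_{j-1;i}$.

\begin{lemma}
\label{newton}
On the graph of $v_\theta$, for $1\leq j\leq k$ and every smooth ambient function $\eta$,
\[
|\dv\dv(\eta T_j)|\leq C\|\eta\|_{C^2}\sum_{i=0}^jS_i,\qquad\int_{B_{1/8}}S_j\leq C .
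\]
\end{lemma}

\begin{proof}
In terms of the generalized Kronecker symbol,
\[
(T_j)^p_q=\frac1{(j-1)!}\,\delta^{p\,p_2\ldots p_j}_{q\,q_2\ldots q_j}A_{p_2}^{q_2}\cdots A_{p_j}^{q_j}.
\]
By the Codazzi equation, $R_{pr}^q:=\nabla_pA_r^q-\nabla_rA_p^q$ is, up to sign, the ambient curvature tensor evaluated on $e_p,e_r,e_q,\nu$. Thus $|R|\leq C$ and $|\nabla_iR|\leq C(1+|\kappa_i|)$. By antisymmetry,
\[
\nabla_p(T_j)^p_q=\frac1{2(j-2)!}\,\delta^{p\,p_2\ldots p_j}_{q\,q_2\ldots q_j}R_{pp_2}^{q_2}A_{p_3}^{q_3}\cdots A_{p_j}^{q_j}
\]
for $j\geq2$, while $\dv T_1=0$. In a principal frame this gives $|\dv T_j|\leq CS_{j-2}$.

Now apply $\nabla^q$. When it falls on a factor $A$, antisymmetry in the lower indices of the symbol produces a second factor $R$. These terms are bounded by $CS_{j-3}$. The terms in which it falls on $R$ are bounded by
\[
C\sum_{q\neq r}(1+|\kappa_q|)S_{j-2;qr}\leq C\sum_q(1+|\kappa_q|)S_{j-2;q}\leq C(S_{j-2}+S_{j-1}),
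\]
because $\kappa_qS_{j-2;q}=S_{j-1}-S_{j-1;q}$. Together with
\[
T_j^{pq}\eta_{;pq}=T_j^{pq}\bar\nabla^2_{pq}\eta+jS_j\,\partial_\nu\eta ,
\]
this proves the first estimate.

Apply the last identity to the coordinate $t$, for which $\partial_\nu t=\omega+O(\delta^2)\geq a$. We multiply by a cutoff and integrate by parts once. This bounds the integral of $S_j$ over a ball by that of $S_{j-1}+S_{j-2}$ over a slightly larger ball. The second estimate follows by induction on $j$.
\end{proof}

\begin{lemma}
\label{integration}
Let $r\leq1/8$ and $0<s<1/2$. Let $G$ be locally semiconcave on the graph of $v_\theta$ over $B_r$, with $|G|\leq C|\log s|$. Suppose that $LG\leq-V+C\cF$ almost everywhere, where $V\geq0$. Then
\[
\int_{B_{r/2}}S_kV\leq C(r)|\log s| .
\]
\end{lemma}

\begin{proof}
By (\ref{fi}), the tensor $T=T_k-(\theta\Psi)^mT_l$ has eigenvalues $mS_kf_i/f$. Let $\eta(x)\geq0$ be a cutoff for $B_{r/2}$ in $B_r$. The singular part of the Hessian of $G$ is nonpositive. So Lemma \ref{newton} gives
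\[
\int\eta\,T^{pq}G_{;pq}\geq\int G\,\dv\dv(\eta T)\geq-C(r)|\log s| ,
\]
where the integrals are over the graph and the Hessian on the left is the pointwise one. Since $S_k\cF\leq CS_{k-1}$ has bounded integral, the result follows.
\end{proof}

We apply this lemma twice, first to the speed of the family and then to the distance between two of its members.

\begin{proposition}
\label{first}
For $0<s<1/2$,
\begin{equation}
\label{inverse}
\int_{B_{1/16}}\frac{dx}{h_\epsilon+s}\leq C|\log s| .
\end{equation}
If $l=0$, there is a function $G\geq-\log(h_\epsilon+s)-C$ with $\|G\|_{W^{1,1}(B_{1/16})}\leq C|\log s|^{1/2}$.
\end{proposition}

\begin{proof}
Let $z=z_\theta+sP$, as in Proposition \ref{family}(e). Then $as\leq z\leq C$ and $Lz\leq-\Psi+C\cF z$. Hence
\[
L\log z\leq-\frac\Psi z-\sum f_i(\log z)_i^2+C\cF .
\]
Since $S_k\geq c$, Lemma \ref{integration} gives, for almost every $\theta$,
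\begin{equation}
\label{speed}
\int_{B_{1/16}}\Big(\frac1z+\sum f_i(\log z)_i^2\Big)\leq C|\log s| .
\end{equation}
Moreover $\int_{1/2}^1z\,d\theta\leq C(h_\epsilon+s)$. So (\ref{inverse}) follows from Jensen's inequality in $\theta$.

If $l=0$, then $f_i\geq c/S_1$, and $S_1$ has bounded integral. By (\ref{speed}) and the Cauchy--Schwarz inequality, $\|\log z\|_{W^{1,1}(B_{1/16})}\leq C|\log s|^{1/2}$. Take $G=-2\int_{1/2}^1\log z\,d\theta$ and use Jensen's inequality again.
\end{proof}

\begin{proposition}
\label{second}
Suppose that $l\geq1$ and $h(0)=0$. There is $r>0$ such that, for all small $s$ and $\epsilon$,
\begin{equation}
\label{energy}
\int_{B_{r/4}}\Big(|D\log(h_\epsilon+s)|^2+\frac{S_1[v_1]}{h_\epsilon+s}\Big)dx\leq C|\log s| .
\end{equation}
\end{proposition}

\begin{proof}
Put $g=h_\epsilon+s$. For $X$ on the graph of $v_{1/2}$, let $d(X)$ be the Riemannian distance from $X$ to the graph of $v_{1,-s}$, for which we use primes. By Proposition \ref{family}(a) and (b), $cg\leq d\leq Cg$. Since $h(0)=0$, we can fix $r\leq1/8$ so that $d\leq1/10$ over $B_r$ for small $s$ and $\epsilon$. A nearest point $Y$ is then interior, and the geodesic from $Y$ to $X$ starts in the direction $\nu'$.

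Let $\Pi$ be the parallel transport from $X$ to $Y$ along this geodesic, and let $O$ be given by Lemma \ref{pairing}. The smooth function
\[
\tilde d(\exp_X\xi)=\dist(\exp_X\xi,\exp'_YO\xi)
\]
touches $d$ from above at $X$. The first and second variation formulas give $\tilde d_i=\langle\Pi e_i,\nu'\rangle$ and
\[
\big(\tfrac12\tilde d^{\,2}\big)_{;ii}\leq|\Pi e_i-Oe_i|^2+Cd^2+d\,\kappa_i\langle\Pi\nu,\nu'\rangle-d\,A'(Oe_i,Oe_i).
\]
The first term on the right is at most $2\tilde d_i^{\,2}$. By (\ref{concave}) and (\ref{small}),
\[
\sum f_i\big(\kappa_i\langle\Pi\nu,\nu'\rangle-A'(Oe_i,Oe_i)\big)\leq\tfrac12\Psi(X)-\Psi(Y)\leq-c .
\]
The gradient terms now cancel:
\[
L\log\tilde d=\frac1{d^2}\Big(L\big(\tfrac12\tilde d^{\,2}\big)-2\sum f_i\tilde d_i^{\,2}\Big)\leq-\frac cd+C\cF .
\]
The function $\log d$ is locally semiconcave, so it satisfies the same inequality almost everywhere. Lemma \ref{integration} and the bound $S_k\geq cS_1$, which is where we use $l\geq1$, yield
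\begin{equation}
\label{Hoverg}
\int_{B_{r/2}}\frac{S_1[v_{1/2}]}g\leq C|\log s| .
\end{equation}

Let $\mathcal A(x,t,p)$ be the area integrand for graphs. It is uniformly convex in $p$ on bounded sets, and $\dv\mathcal A_p-\mathcal A_t=\omega\mathcal AS_1$ along any graph, with the Euclidean divergence. Let $W$ be the vector field $\mathcal A_p$ of $v_{1/2}$ minus that of $v_1$. Then
\[
|W|\leq C(|Dg|+g),\qquad W\cdot Dg\geq c|Dg|^2-Cg^2 .
\]
Since $\mathcal A_t$ is bounded and $S_1[v_{1/2}]\geq c$, we also have
\[
\dv W+cS_1[v_1]\leq CS_1[v_{1/2}].
\]
Multiply this by $\eta^2/g$, where $\eta$ is a cutoff for $B_{r/4}$ in $B_{r/2}$. We have
\[
\int\frac{\eta^2}g\dv W=\int\Big(\eta^2\frac{W\cdot Dg}{g^2}-2\eta\frac{W\cdot D\eta}g\Big)\geq c\int\eta^2\frac{|Dg|^2}{g^2}-C ,
\]
and so (\ref{energy}) follows from (\ref{Hoverg}).
\end{proof}

\section{Proof of Theorem \ref{teorema1}}
\label{section6}

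It suffices to prove each assertion near the origin. By (\ref{regular}), the singular points lie over $\{h=0\}$. We prove (iii) first, then (ii) and (i).

\subsection{The Case $k-l\leq2$}
We show that $h(0)\geq c$. By (\ref{regular}) this gives both smoothness and a curvature estimate.

By (\ref{inverse}) with a fixed small $s$, there is a point $y$ with $\frac1{32}<|y|<\frac1{16}$ and $h(y)\geq c$. Hence there is a uniform $r\in(0,\frac1{64})$ such that $w_\epsilon-v_\theta\geq c$ in $B_{2r}(y)$, for $1-r\leq\theta\leq1$ and small $\epsilon$. Fix such a $\theta$ for which $z=z_\theta$ exists. By (\ref{Abound}), the coefficients of $\cJ$ are bounded in $B_{2r}(y)$. Recall that $z\geq0$, that $\cJ z=-\Psi$, and that $\cJ$ obeys the maximum principle. Comparison with a small multiple of $4r^2-|x-y|^2$ gives
\begin{equation}
\label{seed}
z\geq c\quad\text{in }\bar B_r(y).
\end{equation}

We carry this bound across the annulus $\mathcal R=\{r\leq|x-y|\leq\frac18\}$, which contains the origin. Let $E=\partial_t/|\partial_t|$ and $\xi=\bar\nabla|x-y|$, so that $\xi\perp E$. For unit vectors $\nu$ with $\langle\nu,\partial_t\rangle\geq a$ define
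\[
\pi(\nu)=\frac\nu{\langle\nu,E\rangle}-E,\qquad\Phi(X,\nu)=\exp\big(M|\pi(\nu)+\Lambda\xi|^2\big).
\]
The derivative of $\pi$ in the direction $\xi-\langle\xi,\nu\rangle\nu$ is $\xi/\langle\nu,E\rangle$. So, for $\Lambda$ large, the derivative of $|\pi+\Lambda\xi|^2$ in this direction is at least $1$. The map $\pi$ takes great circles to lines. Hence the spherical Hessian of $|\pi+\Lambda\xi|^2$ is positive definite on the kernel of its differential, and we can fix $M$ so that $\Phi$ is uniformly convex in $\nu$.

On the graph over $\mathcal R$ let $\rho=\Phi(X,\nu)-b|x-y|$, with $b\geq1$. Denote by $\Phi^i$ the components of the spherical gradient of $\Phi$. By (\ref{Lchi}), (\ref{Lnu}) and the Cauchy inequality,
\[
\rho_i=-\kappa_i\Phi^i-b\xi_i+O(1),\qquad L\rho\geq c\,\cE-Cb\cF,\qquad\sum\Phi^i\xi_i\geq c ,
\]
with constants independent of $b$. We claim that, if $b$ and then $\alpha$ are large enough,
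\begin{equation}
\label{barrier}
L\rho+\alpha\sum f_i\rho_i^2\geq\cF-C(b).
\end{equation}
This is clear where $\cF\leq Cb$, and so it holds if $m=1$. Let $m=2$ and choose $i$ with $|\Phi^i|\geq c$ and $|\xi_i|\geq c$. There are constants $c'<C'$ such that, for large $b$, $|\rho_i|\geq c(1+|\kappa_i|)$ unless $c'b\leq|\kappa_i|\leq C'b$. If $|\rho_i|\geq c(1+|\kappa_i|)$, Lemma \ref{algebra}(c) gives $f_i\rho_i^2\geq c\cF$. If $c'b\leq|\kappa_i|\leq C'b$, the same lemma gives either $\cF\leq Cb$ or $\cE\geq cb^2\cF$. In every case (\ref{barrier}) follows.

We may assume that $b\geq32\sup\Phi$. Let $\rho_0=\sup\Phi-b/8$ and $W=e^{\alpha\rho}-e^{\alpha\rho_0}$. Then $W\leq0$ on the outer boundary of $\mathcal R$, and $W(0)\geq c$. For large $\alpha$, (\ref{barrier}) gives $\cJ W\geq LW-C\cF W\geq-C$ in $\{W>0\}$. By (\ref{seed}) and the maximum principle, $z\geq cW$ in that set. Thus $z_\theta(0)\geq c$ for almost every $\theta\in[1-r,1]$. Integration in $\theta$ gives $h(0)\geq c$, and (iii) is proved.

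\subsection{The Case $l\geq1$}
We may assume that $m\geq3$, so that $n\geq4$, and that $h(0)=0$. Let $r$ be as in Proposition \ref{second}, let $Z=\{h=0\}\cap\bar B_{r/8}$, and let $\eta$ be a cutoff for $B_{r/6}$ in $B_{r/4}$. Put $G_s=-\eta\log(h+s)$. Letting $\epsilon\to0$ in (\ref{inverse}) and (\ref{energy}), we get
\[
\int|DG_s|^2\leq C|\log s| .
\]
Since $h$ is Lipschitz, $G_s\geq|\log s|-C$ on the $s$-neighbourhood of $Z$.

Let $\mu$ be a measure on $Z$, of mass $|\mu|$, such that $\mu(B_\rho(x))\leq\rho^{n-2}$ for all $x$ and all $\rho\leq\rho_0$. Let $\mu_s$ be its mollification at scale $s$. The Newtonian potential of $\mu_s$ is at most $C(|\log s|+\rho_0^{2-n}|\mu|)$. By the Cauchy--Schwarz inequality for the Dirichlet form,
\[
(|\log s|-C)|\mu|\leq\int G_s\,d\mu_s\leq C|\log s|^{1/2}|\mu|^{1/2}\big(|\log s|+\rho_0^{2-n}|\mu|\big)^{1/2}.
\]
Letting $s\to0$ gives $|\mu|\leq C$, with $C$ independent of $\rho_0$. By Frostman's lemma \cite[Chapter 8]{MAT}, $\cH^{n-2}(Z)$ is at most a dimensional constant times the supremum of these masses over all $\mu$ and $\rho_0$. Hence $\cH^{n-2}(Z)<\infty$.

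From (\ref{energy}) and Fatou's lemma we also obtain
\[
\int_{B_{r/4}\cap\{0<h<s\}}|D^2u|\leq Cs|\log s| .
\]
We sum over dyadic values of $s$ and use (\ref{regular}). This gives $D^2u\in L^p(B_{r/4}\cap\{h>0\})$ for $p<1+1/(2N)$. Together with the $W^{2,1}$ regularity proved next, and the fact that $\{h=0\}$ is Lebesgue null near the origin, this completes (ii).

\subsection{The General Case}
If $l\geq1$, we have just seen that the singular set is $\cH^{n-1}$-null. Let $l=0$ and $Z=\{h=0\}\cap\bar B_{1/32}$. Given a small $s$, take $\epsilon$ so small that $h_\epsilon<s$ on $Z$. Let $G$ be as in Proposition \ref{first}. Then $2G/|\log s|\geq1$ near $Z$, and this function has $W^{1,1}$ norm at most $C|\log s|^{-1/2}$. So the compact set $Z$ has zero $1$-capacity, which is equivalent to $\cH^{n-1}(Z)=0$; see \cite[Section 5.6.3]{EG}.

Finally, $|D^2v_1|\leq C(1+S_1[v_1])$ is bounded in $L^1(B_{1/8})$, by Lemma \ref{newton}. Hence $Du$ has bounded variation there. The derivative of such a map does not charge $\cH^{n-1}$-null sets \cite[Lemma 3.76]{AFP}, and $u$ is smooth off a closed set of this kind. Thus $u\in W^{2,1}$ near the origin. \qed

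\section{Convex Solutions}
\label{section7}

In this section $\bar M$ has constant curvature, and we use a chart in which geodesics are straight lines. The normalization of Section \ref{section2} preserves this property for $|X|\leq10K$. In such a chart the second fundamental form of a graph $t=\varphi(x)$ is $\omega D^2\varphi$, and local convexity of $\Sigma$ means convexity of $u$. If $k=n$, every function touching $u$ from above has positive Hessian, so $u$ is convex.

For positive $\kappa_1\geq\cdots\geq\kappa_n$, $S_j$ is comparable to $\kappa_1\cdots\kappa_j$. So if a quadratic polynomial with Hessian eigenvalues $\lambda_1\geq\cdots\geq\lambda_n>0$ touches $u$ from above in $B_1$, then
\begin{equation}
\label{product}
\lambda_{l+1}\cdots\lambda_k\geq c .
\end{equation}

\begin{lemma}
\label{flat}
If $u$ is convex and singular at a point, then that point is the centre of a disc of dimension $n-k+1$ on which $u$ is affine.
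\end{lemma}

\begin{proof}
We may take the point to be the origin. Let $\ell_0$ be a supporting linear function there. Let $V$ be the set of vectors $y$ such that $\pm ty$ lie in the convex set $\{u=\ell_0\}$ for some $t>0$. It is a linear subspace. We suppose that $\dim V\leq n-k$ and prove that $u$ is smooth near $0$.

Let $Q(y)=\Lambda|y_{V^\perp}|^2-|y_V|^2$, which has at least $k$ eigenvalues equal to $\Lambda$. For $\Lambda$ large, every function $w=\ell+\varepsilon Q$ with $\ell$ affine, $\varepsilon>0$ and $|w|,|Dw|\leq2K$ in $B_{1/4}$ is admissible there. We claim that, for some arbitrarily small $\varepsilon$, one can choose $\ell$ so that $w(0)>0$ and $w\leq u$ on $\partial B_{1/4}$.

If not, the convex envelope of the restriction of $u-\varepsilon Q$ to $\partial B_{1/4}$ is nonpositive at $0$ for all small $\varepsilon$. So there are probability measures $\mu_\varepsilon$ on this sphere, with barycentre $0$, such that
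\[
0\leq\int u\,d\mu_\varepsilon\leq\varepsilon\int Q\,d\mu_\varepsilon ,
\]
the first inequality being Jensen's. A weak limit $\mu$ is supported in $\{u=\ell_0\}$ and has $\int Q\,d\mu\geq0$. Its barycentre $0$ lies in the relative interior of the convex hull of its support. Hence the support lies in $V\setminus\{0\}$, where $Q<0$. This contradiction proves the claim.

For small $\varepsilon$ the two inequalities in the claim force $|w|,|Dw|\leq2K$. We apply Proposition \ref{pogorelov}(b) in $B_{1/4}$ to $w$ and the approximations $v_1\geq u$. Their curvatures are uniformly bounded near $0$, so $u$ is smooth there.
\end{proof}

For $0<\rho\leq1/4$, let $Z_\rho$ be the set of points of $B_{1/2}$ which are centres of $(n-k+1)$-discs of radius $\rho$ on which $u$ is affine. By Lemma \ref{flat}, Theorem \ref{teorema2} follows from the next proposition.

\begin{proposition}
\label{covering}
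Let $l\geq1$ and $m\geq2$. If $u$ is convex and Lipschitz in $B_1$ and satisfies (\ref{product}), then $\cH^{n-\gamma}(Z_\rho)<\infty$.
\end{proposition}

\begin{proof}
Constants may depend on $\rho$. Extend $u$ to a convex Lipschitz function on $\R^n$ and set $w=u+\frac12|x|^2$. For small $s>0$ and $x\in Z_\rho$ consider the set of approximate slopes
\[
D_x=\{p:\ w(y)\geq w(x)+p\cdot(y-x)-s\ \text{ for all }y\in\R^n\}.
\]
It is compact and convex, it lies in a fixed ball, and it contains a ball of radius $\sqrt{2s}$. By John's lemma there are a point $p_x$ and an ellipsoid $E_x$ centred at the origin with
\[
p_x+E_x\subset D_x\subset p_x+nE_x .
\]
Let $R_x=\{y: e\cdot y\leq s\text{ for all }e\in E_x\}$. Denote its semiaxes by $r_1\leq\cdots\leq r_n$ and put $\lambda_i=s/r_i^2$. Then
\begin{equation}
\label{axes}
r_n\leq C\sqrt s,\qquad\lambda_1\geq\cdots\geq\lambda_n\geq c,\qquad|E_x|=c_n\prod_{i=1}^nr_i\lambda_i .
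\end{equation}

\emph{Step 1: the covering.} Choose a maximal family of points $x_\alpha\in Z_\rho$ for which the sets $p_{x_\alpha}+\frac12E_{x_\alpha}$ are disjoint. It is finite, and
\begin{equation}
\label{packing}
\sum_\alpha|E_{x_\alpha}|\leq C .
\end{equation}
For any $x\in Z_\rho$, the set $D_x$ contains a point $p$ of some $p_{x_\alpha}+\frac12E_{x_\alpha}$. If $q\in D_{x_\alpha}$, adding the defining inequalities gives $(q-p)\cdot(x-x_\alpha)\leq2s$. Since $p+\frac12E_{x_\alpha}\subset D_{x_\alpha}$, it follows that $x\in x_\alpha+4R_{x_\alpha}$. These ellipsoids therefore cover $Z_\rho$.

\emph{Step 2: the shape of the ellipsoids.} Fix $x\in Z_\rho$ and a subgradient $p_0$ of $w$ at $x$. Let $\tilde w(y)=w(x+y)-w(x)-p_0\cdot y\geq0$. Suppose that $\tilde w(y)=s$, and let $q$ be a subgradient of $\tilde w$ at $y$. Then $q\cdot y\geq s$. With $t=s/(q\cdot y)\leq1$ we have, for every $y'$,
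\[
\tilde w(y')\geq t\,\tilde w(y')\geq t\big(s+q\cdot(y'-y)\big)\geq tq\cdot y'-s .
\]
So both $p_0$ and $p_0+tq$ lie in $D_x$, and $tq\in2nE_x$. As $tq\cdot y=s$, the point $y$ is not interior to $\frac1{2n}R_x$. Consequently $\tilde w\leq s$ on $\frac1{2n}R_x$.

The function $\tilde u=\tilde w-\frac12|y|^2$ is $u(x+y)$ minus a supporting affine function. It vanishes on the flat disc centred at $x$. Hence $0\leq\tilde u\leq s$ on the convex hull of this disc and $\frac1{2n}R_x$. The John ellipsoid $R'$ of this symmetric hull has ordered semiaxes satisfying $r_i'\geq cr_i$ and $r_k'\geq c\rho$. In coordinates along its axes, $\tilde u-2s\sum(y_i/r_i')^2$ vanishes at $0$ and is negative on $\partial R'$. It therefore has an interior maximum, and (\ref{product}) gives $\prod_{i=l+1}^ks/r_i'^2\geq c$. Thus
\begin{equation}
\label{shape}
s^{-1}\leq C\lambda_{l+1}\cdots\lambda_{k-1}.
\end{equation}

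\emph{Step 3: the content of one ellipsoid.} Let $j=\lceil\gamma\rceil\leq k-1$. Define weights $\alpha_i=1$ for $i<j$, $\alpha_j=\gamma-j+1$ and $\alpha_i=0$ for $i>j$. Their sum is $\gamma$. The ellipsoid $4R_x$ is covered by $C\prod_{i>j}(r_i/r_j)$ balls of radius $r_j$. By (\ref{shape}), the sum of the $(n-\gamma)$-th powers of their radii is at most
\begin{equation}
\label{content}
C\prod_{i=1}^nr_i^{1-\alpha_i}=Cs^{-\gamma/2}\prod_{i=1}^nr_i\lambda_i^{\alpha_i/2}\leq C\prod_{i=1}^nr_i\;\prod_{i=1}^{k-1}\lambda_i^{e_i},
\end{equation}
where $e_i=\alpha_i/2$ for $i\leq l$ and $e_i=(\alpha_i+\gamma)/2$ for $l<i\leq k-1$.

The definition (\ref{gamma}) says precisely that $\sum e_i=\gamma m/2=k-1$. We claim that $e_1+\cdots+e_p\leq p$ for all $p\leq k-1$. This is clear for $p\leq l$. For $l\leq p\leq k-1$ the sum is at most $\frac\gamma2(1+p-l)$. This affine function of $p$ equals $p$ at $p=k-1$. It is at most $p$ at $p=l$, because $\gamma\leq2l$ is equivalent to $(l-1)(m-1)\geq0$. The claim follows.

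Since the $\log\lambda_i$ are nonincreasing, summation by parts gives $\prod\lambda_i^{e_i}\leq\lambda_1\cdots\lambda_{k-1}$. By (\ref{axes}), the quantity (\ref{content}) is then at most $C|E_x|$. Summing over the covering of Step 1 and using (\ref{packing}), we have covered $Z_\rho$ by balls of radius at most $C\sqrt s$, with a bounded sum of $(n-\gamma)$-th powers of the radii. Now let $s\to0$.
\end{proof}

\section{Examples -- Proof of Theorem \ref{teorema3}}
\label{section8}

We first construct a subsolution in the unit ball $B$ of $\R^k$. Let $l\geq1$, $m\geq3$ and $\varsigma=1-2/m\in(0,1)$. Let $\mathcal C\subset[0,1]$ be the symmetric Cantor set of measure zero, with left endpoint $0$, whose $2^{j-1}$ gaps of generation $j$ have length $(j^22^j)^{-1/\varsigma}$. Its $2^j$ intervals of generation $j$ have comparable length. So every nonempty relatively open part of $\mathcal C$ has Hausdorff dimension $\varsigma$.

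Put $d=\dist(\cdot,\mathcal C)$. The function $d^{\varsigma-1}$ is locally integrable, because $\sum j^{-2}<\infty$. Let $g$ be the power $1+\varsigma$ of a Whitney regularization of $d$. Then $g$ is $C^1$, $g'$ is locally absolutely continuous, and
\[
cd^{1+\varsigma}\leq g\leq Cd^{1+\varsigma},\qquad|g'|\leq Cd^{\varsigma},\qquad|g''|\leq Cd^{\varsigma-1}.
\]
Take $V\in W^{2,1}_{\rm loc}(\R)$ with $V''=\Lambda d^{\varsigma-1}$, and define
\[
u_0(x)=\sum_{i<k}\big(V(x_i)+g(x_i)x_k^2\big)\in C^1(\bar B)\cap W^{2,1}(B).
\]
We have $g'^2/g\leq Cd^{\varsigma-1}$. So for $\Lambda$ large, with $d_*=\max_{i<k}d(x_i)\leq1$,
\[
D^2u_0\geq c\operatorname{diag}\big(d_*^{\varsigma-1},\ldots,d_*^{\varsigma-1},d_*^{1+\varsigma}\big)\quad\text{almost everywhere in }B .
\]
The product of the $m$ smallest entries of this diagonal matrix is $1$, since $(m-1)(\varsigma-1)+1+\varsigma=0$. Hence $u_0$ is convex and $F(D^2u_0)\geq c$ almost everywhere. By concavity the same inequality holds for the mollifications of $u_0$. Their gradients are bounded, so their Euclidean graphs have $f(\kappa)\geq c_0>0$. In the limit, $u_0$ is a viscosity subsolution of (\ref{P}) with $\Psi=c_0$. It is affine on the chords of $B$ that make up
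\[
Z=(\mathcal C^{k-1}\times\R)\cap B,\qquad\dim_{\cH}Z\geq(k-1)\varsigma+1=k-\gamma .
\]

For $l=0$ and $k\geq3$ we take instead the examples of \cite[Section 4]{MOO}. Given $\varepsilon>0$, they provide a convex Lipschitz function $u_0$ on a ball $B\subset\R^k$, with $\det D^2u_0\geq1$, which is affine on a family of chords whose union $Z$ has dimension greater than $k-1-\varepsilon$. This too is a subsolution of (\ref{P}) for some constant $c_0>0$.

In either case, let $u$ be the supremum of the convex subsolutions in $C(\bar B)$ that do not exceed $u_0$ on $\partial B$. By Perron's argument $u$ is a convex viscosity solution in $B$. We have $u\geq u_0$, and convexity gives $u\leq u_0$ on each chord in $Z$. So $u$ is affine on these chords. A $C^2$ solution in $k$ variables has positive definite Hessian, and therefore every point of $Z$ is singular.

Finally, regard $u$ as a function of $(x,y)\in B\times\R^{n-k}$ that does not depend on $y$. We check that it is still a viscosity solution. Any test function $\varphi$ has $D_y\varphi=0$ at the contact point $(x_0,y_0)$.

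If $\varphi$ touches from above, minimize $\varphi+\varepsilon|y-y_0|^2$ locally in $y$. The resulting function $\varphi_\varepsilon(x)$ touches $u$ from above and satisfies $D^2\varphi+2\varepsilon I\geq D^2\varphi_\varepsilon\oplus0$ at the contact point. Letting $\varepsilon\to0$ gives $\kappa[\varphi]\in\Gamma$ and $F[\varphi]\geq c_0$.

If an admissible $\varphi$ touches from below, let $A_x$ and $A_y\leq0$ be the diagonal blocks of its second fundamental form. Averaging with the reflection $y\mapsto-y$ and using concavity, we get
\[
F[\varphi]\leq F(A_x\oplus A_y)\leq F(A_x\oplus0)\leq c_0 .
\]
The last inequality holds because $\varphi(\cdot,y_0)$ is an admissible test function in $k$ variables.

The singular set of this solution contains $Z\times\R^{n-k}$. If $l=0$, its dimension exceeds $n-1-\varepsilon$. If $l\geq1$, its dimension is at least $n-\gamma$, and equality holds by Theorem \ref{teorema2}. \qed

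\end{document}
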